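\documentclass[a4paper]{article}
\usepackage[a4paper,left=2.5cm,bottom=2cm,right=2.5cm,top=2cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\arccosh}{arccosh}

\begin{document}
\title{Efficient truncated quadratic variation for every degree of jump activity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate the integrated volatility of an It\^o semimartingale with stable-like small jumps from $n$ equidistant observations. We expand the smoothly truncated quadratic variation to every order. From the expansion we construct one estimator, with a data-driven truncation function, which is efficient in rate and variance for every activity index $\alpha\in(0,2)$. Without symmetry of the jumps, efficiency for semimartingales was known for $\alpha<8/5$. We allow any finite number of indices, which may be random and vary in time, and the estimator uses neither their values nor their number. When the small jumps are an arbitrary mixture of stable laws with indices at most $\alpha$, we show that efficiency is still possible for $\alpha<3/2$, whereas for $\alpha>3/2$ the minimax error is $n^{-\sqrt{1-\alpha/2}+o(1)}$.
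\end{abstract}

\section{Introduction}
Let $X$ be a one-dimensional It\^o semimartingale with continuous martingale part $\int_0^\cdot a_s\,dW_s$, observed at the times $t_i=i/n$, $0\le i\le n$. Given a weight function $f$, we want to estimate
$$IV:=\int_0^1 f(X_s)\,a_s^2\,ds .$$
If $X$ is continuous, the error of the realized variance, multiplied by $\sqrt n$, converges stably in law to $N(0,2\int_0^1f^2(X_s)a_s^4ds)$. As usual, we call \emph{efficient} an estimator which has the same limit in the presence of jumps.

The truncated quadratic variation of Mancini \cite{Man09} discards the increments larger than a threshold $n^{-\beta}$. For a suitable $\beta$ it is efficient when the activity index $\alpha$ of the jumps is below $1$. For stable jumps its bias has order $n^{-\beta(2-\alpha)}$, which dominates when $\alpha\ge1$ \cite{Man11}. Removing this bias requires some structure: Jacod and Rei\ss{} \cite{JR} proved that, if one only knows a bound on the $r$-th powers of the jumps with $r>1$, no estimator has a uniform error smaller than $(n\log n)^{-(2-r)/2}$. See \cite{Liu} for the role of the logarithm.

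Our starting point is the work of Amorino and Gloter \cite{AG} on symmetric stable-like jumps. They study
\begin{equation}\label{eq:Qn}
Q_n=\sum_{i=0}^{n-1}f(X_{t_i})(\Delta X_i)^2\,\varphi(n^{\beta}\Delta X_i),\qquad \Delta X_i=X_{t_{i+1}}-X_{t_i},
\end{equation}
with a smooth cut-off $\varphi$, identify the first term of the bias, and cancel it by the choice of $\varphi$. For known $\alpha<4/3$ this gives the error $o_\PP(n^{-1/2+\epsilon})$ for each $\epsilon>0$.

Efficiency under stable-like jumps is known in the following cases. Jacod and Todorov \cite{JT14} obtain it from local characteristic functions when $\alpha<3/2$ or the small jumps are symmetric. In general they obtain the rate $\sqrt n$ with twice the efficient variance, and \cite{JT16} gives rate-efficient estimators for several indices. Mies \cite{Mies} obtains efficiency for all $\alpha<2$ and a given number of indices when $X$ is a L\'evy process. For semimartingales with asymmetric jumps, the best result we know is that of Boniece, Figueroa-L\'opez and Han \cite{BFH}. They remove two bias terms from the truncated variation and obtain efficiency for one constant index $\alpha<8/5$; see \cite{BFZ} for spot volatility. They leave open the range $\alpha\ge 8/5$ and the case of several indices, and ask how broad a model still allows efficiency.

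We treat jumps whose L\'evy measure is a mixture of one-sided stable measures with indices at most $\alpha<2$, up to a remainder of activity $r\in[\alpha/2,\alpha]$. We prove three things.
\begin{enumerate}
\item The truncated quadratic variation has an explicit expansion to every order (Theorem \ref{th:exp}). In the model of \cite{AG} the remainder is $O_\PP(n^{-\beta(2-\alpha/2)})$ for every $\alpha\in(0,2)$ and $\beta\in(0,1/2)$.
\item If there are locally finitely many indices and $r<1$, a single estimator is efficient for all $\alpha\in(0,2)$ (Theorem \ref{th:eff}). It needs no symmetry, no separation of the indices and no knowledge of any parameter. The indices may be stochastic processes.
\item With no restriction on the number of indices, the minimax error is $n^{-(\rho\wedge\frac12)+o(1)}$, where
\begin{equation}\label{eq:rho}
\rho=\rho(\alpha,r):=\tfrac12\sqrt{(2-\alpha)(2+\alpha-2r)},
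\end{equation}
and there is an efficient estimator if $\rho>1/2$ (Theorems \ref{th:up} and \ref{th:low}). For $r=\alpha$ this is the exponent of \cite{JR}. For $r=\alpha/2$, and also for mixtures with no remainder, it is $\sqrt{1-\alpha/2}$.
\end{enumerate}
We do not decide whether efficiency holds on the boundaries $r=1$ in the second statement and $\rho=1/2$ in the third. The tuning sequences are chosen for asymptotic purposes, and we make no claim about finite samples.

Several ideas come from earlier work. Iterating Dynkin's formula is a standard way to get small-time expansions, see \cite{FH}. Linear combinations over scales are used to estimate the jump activity in \cite{Reiss,Bull}, and combinations over sampling frequencies go back to \cite{ZMA}. The selection of the truncation function adapts the filtering argument of Juditsky and Nemirovski \cite{JN}. The lower bound matches characteristic exponents at low frequencies as in \cite{JR}, and uses the fact, seen in \cite{AJ}, that the activity $\alpha/2$ is the limit of what can be detected under jumps of activity $\alpha$.

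Section \ref{S:model} describes the model and Section \ref{S:main} states the results. Section \ref{S:single} specializes them to the setting of \cite{AG}. Section \ref{S:prel} collects the tools for the proofs, which are in Section \ref{S:proofs}. Section \ref{S:prop} proves an approximation result needed for the lower bound, and the Appendix proves three technical lemmas.

\section{Model, assumptions}\label{S:model}
On a filtered space $(\Omega,\mathcal F,(\mathcal F_t),\PP)$ we write
$$X_t=X_0+\int_0^tb_sds+\int_0^ta_sdW_s+\int_0^t\!\!\int\chi(y)\big(\mu^X(ds,dy)-F_s(dy)ds\big)+\int_0^t\!\!\int(y-\chi(y))\mu^X(ds,dy).$$
Here $\mu^X$ is the jump measure of $X$, $F_s(dy)ds$ is its compensator and $\chi(y)=(-1)\vee(y\wedge1)$. We set $c_t=a_t^2$. The tail of a measure $\nu$ is $\bar\nu(y)=\nu((y,\infty))$ for $y>0$ and $\bar\nu(y)=\nu((-\infty,y))$ for $y<0$.

\subsection{Assumptions}
We fix
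$$0<\alpha<2,\qquad \tfrac\alpha2\le r\le\alpha,\qquad 0<\alpha_0\le\tfrac\alpha2,\qquad A\ge1,\qquad H:=\tfrac12\big(1+\tfrac\alpha2-r\big)\in(0,\tfrac12].$$
For $\theta=(p,\sigma)\in\Theta:=[\alpha_0,\alpha]\times\{-1,1\}$ let
$$\nu_\theta(dy)=p\,|y|^{-1-p}1_{\{\sigma y>0\}}dy .$$
For a signed measure $m$ on $\Theta$, $\|m\|$ is the total variation norm, and $\|m\|_*$ is the supremum of $\int\psi\,dm$ over the functions $\psi$ which are bounded by $1$ and $1$-Lipschitz in $p$.

\medskip\noindent\textbf{A1}: $|b_t|+c_t\le A$.

\medskip\noindent\textbf{A2 (Jumps)}: There is a progressively measurable family $(m_t)$ of signed measures on $\Theta$, with $\|m_t\|\le A$, such that $T_t:=\bar F_t-\int\bar\nu_\theta\,m_t(d\theta)$ satisfies
$$\int_{-1}^1|y|^{r-1}|T_t(y)|\,dy\le A .$$

\noindent\textbf{A3}: For each $\Delta\in(0,1]$, with $t(\Delta)=\Delta\lfloor t/\Delta\rfloor$,
$$\E\int_0^1\big(|c_t-c_{t(\Delta)}|^2+\|m_t-m_{t(\Delta)}\|_*^2\big)dt\le A\Delta^{2H}.$$

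\noindent The last assumption is used only in Theorem \ref{th:eff}.

\medskip\noindent\textbf{A4 (Finitely many indices)}: Almost surely there are an integer $M$ and $\kappa>0$, possibly random, with the following property. For each interval $I\subset[0,1]$ there is a union $U$ of $M$ closed intervals of length at most $M|I|^\kappa$ such that $m_t$ is carried by $U\times\{-1,1\}$ for all $t\in I$.

\medskip
We take $f$ bounded with two bounded continuous derivatives, and write $f_t=f(X_t)$. Our statements in probability and in law extend by localization to any $f\in C^2$, and to any $X$ for which there are stopping times $\tau_k$, with $\PP(\tau_k\ge1)\to1$, such that each stopped process $X^{\tau_k}$ satisfies the assumptions with some $A=A_k$. Stopping adds at most $O(\Delta)$ to the left side of A3.

No independence is assumed, and $b_t$ and $T_t$ need no regularity in time. The number $\alpha$ is only an upper bound for the indices. Increasing $r$ weakens both A2 and A3. In particular, for $\alpha\ge1$ the condition $r<1$ allows any regularity $H>\alpha/4$, so the volatility need not be a semimartingale.

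For $r\le1$ we have $\int_0^1y^{r-1}|1_{\{z+\delta>y\}}-1_{\{z>y\}}|dy\le(|\delta|\wedge1)^r/r$. Hence A2 is preserved, with another $A$, when one adds a jump component whose L\'evy measure integrates $|y|^r\wedge1$ boundedly, even if it has common jumps with $X$. After localization, the models of \cite{AG,JT14,BFH} thus satisfy A1--A4 with $r<1$.

The main example for A4 is $m_t=\sum_{k}\gamma_t^k\delta_{(\alpha_t^k,\sigma_k)}$, a finite sum. Then A3 is a mean-square condition on $c$, $\gamma^k$ and $\alpha^k$, and A4 holds if the paths of the $\alpha^k$ are piecewise H\"older. It also holds if $\alpha^k_t$ is a $C^2_b$ function of $X_t$. Indeed, a move of size $\ell^{1/4}$ within time $\ell$ after a stopping time then has conditional probability $O(\ell^{1/2})$. By the Borel--Cantelli lemma, only finitely many dyadic intervals contain three successive such moves, $\ell$ being their length.

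We shall compare $X$ with the continuous process
$$X'_t=\int_0^tb'_sds+\int_0^ta_sdW_s,\qquad b'_t:=1_{\{r<1\}}\Big(b_t-\int_{-1}^1\sgn(y)T_t(y)dy\Big),$$
where $b'=0$ if $r\ge1$; in all cases $|b'_t|\le2A$. Unless stated otherwise, $C$ denotes a constant depending only on $\alpha,\alpha_0,r,A,f$. The mesh $\Delta$ and the threshold $u$ will always satisfy
\begin{equation}\label{eq:range}
0<\Delta\le\tfrac13,\qquad \sqrt\Delta\,\log(1/\Delta)\le u\le1,
\end{equation}
so that $\Delta\le u^2$. The following estimates are proved in the Appendix.

\begin{lemma}\label{l:incr}
Suppose that A1 and A2 hold. Then $\bar F_t(y)\le C|y|^{-\alpha}$ for $0<|y|\le1$. Fix $t$ and put $Y_s=X_{t+s}-X_t$, $Y'_s=X'_{t+s}-X'_t$ and $J_s=Y_s-Y'_s$. Under \eqref{eq:range}, for $0\le s\le\Delta$,
$$\E(|J_s|\wedge u)^2\le C\Delta u^{2-\alpha},\qquad \PP(|Y'_s|>u/2)\le C\Delta^4,\qquad \PP(|Y_s|>u)\le C\Delta u^{-\alpha},$$
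and $\E[|Y'_s|^k\,|\,\mathcal F_t]\le C\Delta^{k/2}$ for $1\le k\le8$.
\end{lemma}

\section{Setting and main results}\label{S:main}
Let $\varphi$ be an even $C^\infty$ function, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Put
$$G(x)=x^2\varphi(x),\qquad g_u(x)=x^2\varphi(x/u)=u^2G(x/u).$$
For a mesh $\Delta$ let $t_i=i\Delta$. For an interval $I\subset[0,1]$ define
$$Q(I,\Delta,u)=\sum_i f_{t_i}\,g_u(X_{t_{i+1}}-X_{t_i}),\qquad R(I,\Delta)=\sum_if_{t_i}(X'_{t_{i+1}}-X'_{t_i})^2,$$
where the sums run over the $i$ with $t_i\in I$ and $t_{i+1}\le1$. The variable $R(I,\Delta)$ is not observed, and it does not depend on the threshold. We set $R_n=R([0,1],1/n)$. By Lemma \ref{l:R} below,
\begin{equation}\label{eq:Zn}
Z_n:=\sqrt n\,(R_n-IV)\longrightarrow N(0,V)\quad\text{stably in law},\qquad V:=2\int_0^1f_s^2a_s^4\,ds .
\end{equation}

\subsection{Main results}
To write the coefficients of the expansion, let $q=(1+\frac\alpha4)\wedge(2-\frac\alpha2)$, so that $q>1$. Put $\Theta_1=\Theta$, and for $j\ge2$ let $\Theta_j$ be the set of $(\theta_1,\dots,\theta_j)\in\Theta^j$ whose indices $p_1,\dots,p_j$ all exceed $q$. For $p>1$ define
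$$L^0_\theta h(x)=\int[h(x+y)-h(x)-yh'(x)]\,\nu_\theta(dy).$$
For $l\ge0$ we set, on $\Theta_1$ and on $\Theta_j$ respectively,
$$d_l(\theta)=\int[G^{(2l)}(y)-G^{(2l)}(0)]\,\nu_\theta(dy),\qquad d_l(\theta_1,\dots,\theta_j)=L^0_{\theta_1}\cdots L^0_{\theta_j}G^{(2l)}(0).$$

\begin{theorem}\label{th:exp}
Suppose that A1--A3 hold. For each integer $K\ge1$, each interval $I$ and each $(\Delta,u)$ satisfying \eqref{eq:range},
\begin{equation}\label{eq:exp}
Q(I,\Delta,u)=R(I,\Delta)+\sum_{\substack{j\ge1,\ l\ge0\\ j+l\le K}}\frac{\Delta^{j+l-1}}{j!\,l!}\int_If_t\Big(\frac{c_t}2\Big)^l\int_{\Theta_j}d_l\;u^{2-2l-p_1-\dots-p_j}\,dm_t^{\otimes j}\,dt+\cE .
\end{equation}
With $\Gamma_K=C^K\max_{i\le2K+2}\|G^{(i)}\|_\infty$, the coefficients in \eqref{eq:exp} satisfy $|d_l|\le\Gamma_K$, and
$$\E|\cE|\le\Gamma_K\big(u^{2-r}+(\Delta/u^2)^K\big).$$
\end{theorem}

All the exponents of $u$ in \eqref{eq:exp} belong to
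\begin{equation}\label{eq:S}
\mathbb S=\{s\le2:\ |s|\ge s_0\},\qquad s_0=\min(2-\alpha,\ \alpha_0,\ 2q-2)>0 .
\end{equation}
They may be arbitrarily close to one another, but they stay away from $0$. This is enough to recover the constant term $R(I,\Delta)$ without estimating them, as follows. For $n\ge3$ set
\begin{equation}\label{eq:tuning}
K=\lceil\log\log n\rceil,\qquad N=\lceil\sqrt{\log n}\,\rceil,\qquad u_n=n^{-\frac12+\frac1K},\qquad B_n=\lceil n^{1/K}\rceil .
\end{equation}
Let $\mathcal W$ be the set of $w=(w_0,\dots,w_N)$ with $\sum w_j=1$ and $\sum|w_j|\le e^N$. For $y=(y_0,\dots,y_{2N})$ write $(w*y)_k=\sum_{j=0}^Nw_jy_{j+k}$, and let
\begin{equation}\label{eq:LP}
\hat w(y)\ \text{ minimize }\ \max_{0\le k\le N}\big|(w*y)_k-(w*y)_0\big|\ \text{ over } w\in\mathcal W .
\end{equation}
This is a linear program; we take the solution of least Euclidean norm. Divide $[0,1)$ into $B_n$ half-open intervals $I$ of equal length, put $y^I_j=Q(I,1/n,2^ju_n)$, and define
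$$\widehat{IV}_n=\sum_I\big(\hat w(y^I)*y^I\big)_0,\qquad \hat V_n=\frac{2n}3\sum_{i=0}^{n-1}f_{t_i}^2\,g_{u_n}(\Delta X_i)^2 .$$
On each block, $\widehat{IV}_n$ is a truncated quadratic variation with the truncation function $\sum_j\hat w_j\varphi(\cdot/2^j)$, chosen to make the result as insensitive as possible to the threshold. For this estimator we take $\varphi$ such that $\|\varphi^{(i)}\|_\infty\le(C_0i)^{C_0i}$ for some $C_0$ and all $i\ge1$. The usual cut-off built from $e^{-1/(1-x^2)}$ has this property.

\begin{theorem}\label{th:eff}
Suppose that A1--A4 hold, for some $\alpha\in(0,2)$. Then for each $\epsilon>0$
\begin{equation}\label{eq:eff}
\widehat{IV}_n-IV=\frac{Z_n}{\sqrt n}+O_\PP\big(n^{-1+\frac r2+\epsilon}\big),\qquad\text{and}\qquad \hat V_n\xrightarrow{\PP}V .
\end{equation}
In particular, if $r<1$, then $\sqrt n(\widehat{IV}_n-IV)\to N(0,V)$ stably in law, and $\sqrt{n/\hat V_n}\,(\widehat{IV}_n-IV)\to N(0,1)$ stably in law on $\{V>0\}$.
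\end{theorem}

If $M$ and $\kappa$ are fixed constants, the proof bounds the remainder in \eqref{eq:eff} in $L^1$, uniformly over the model. For $r>1$ the exponent $1-r/2$ is then optimal, because the L\'evy processes used in the lower bound of \cite{JR} satisfy our assumptions with $m=0$.

We now drop A4. Let $\mathcal S(\alpha,r)$ be the class of processes satisfying A1--A3, with $\alpha_0$ and $A$ fixed, and let $\rho$ be given by \eqref{eq:rho}.

\begin{theorem}\label{th:up}
For each $\epsilon>0$ there is a linear combination $\widetilde{IV}_n$ of truncated quadratic variations, with deterministic coefficients depending only on $(\alpha,r,\epsilon,n)$, such that
$$\sup_{\mathcal S(\alpha,r)}\E\Big|\widetilde{IV}_n-IV-\frac{Z_n}{\sqrt n}\Big|=O\big(n^{-\rho+\epsilon}+(n\log n)^{-1/2}\big).$$
Consequently $\sup_{\mathcal S(\alpha,r)}\E|\widetilde{IV}_n-IV|=O(n^{-1/2}+n^{-\rho+\epsilon})$, and $\widetilde{IV}_n$ is efficient if $\rho-\epsilon>1/2$.
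\end{theorem}

\begin{theorem}\label{th:low}
Let $f\equiv1$. For any estimators $U_n$ based on $(X_{i/n})_{0\le i\le n}$,
$$\liminf_{n\to\infty}\ \sup_{\mathcal S(\alpha,r)}\PP\big(|U_n-IV|\ge n^{-\rho}(\log n)^{-4}\big)\ge\tfrac12 .$$
The supremum may be restricted to symmetric L\'evy processes for which $m$ is nonnegative with finite support. If $r=\alpha/2$, one may further require $T=0$.
\end{theorem}

Since $n^{-1/2}$ cannot be improved even for Brownian motion, the minimax exponent on $\mathcal S(\alpha,r)$ is $\rho\wedge\frac12$. Theorem \ref{th:low} also shows that, for $\alpha>3/2$, no estimator can achieve the rate of Theorem \ref{th:eff} uniformly in the number of indices. This is so even for a Brownian motion plus finitely many independent symmetric stable processes.

\section{Unbiased estimation in the case of one known index}\label{S:single}
In \cite{AG} the jump part of $X$ is $\int\gamma(X_{s-})dL_s$. The function $\gamma$ is Lipschitz, and $|\gamma|$ is bounded above and away from $0$. The L\'evy density of $L$ is $\bar g(z)|z|^{-1-\alpha}$, and the hypotheses on $\bar g$ imply $|\bar g(z)-1|\le C(|z|\wedge1)$. Take
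$$m_t=\alpha^{-1}|\gamma(X_{t-})|^\alpha\big(\delta_{(\alpha,1)}+\delta_{(\alpha,-1)}\big).$$
Then $|T_t(y)|\le C\int_{|y|}^\infty(z\wedge1)z^{-1-\alpha}dz$, so A2 holds with $r=\alpha/2$. As $a$ and $X$ are It\^o semimartingales, A1 and A3 hold after localization.

Let $\beta\in(0,1/2)$ and fix $K\ge(1-2\beta)^{-1}$. Theorem \ref{th:exp} expands the estimator \eqref{eq:Qn} with a remainder $O_\PP(n^{-\beta(2-\alpha/2)})$. The term $(j,l)=(1,0)$ is
$$n^{-\beta(2-\alpha)}\int_\R\varphi(y)|y|^{1-\alpha}dy\int_0^1f(X_s)|\gamma(X_s)|^\alpha ds,$$
which is the bias found in \cite{AG}, up to the normalization of the stable law. The term $(1,1)$ is the smooth analogue of the second term in \cite{BFH}. All the terms can be cancelled at once by a fixed truncation function.

\begin{corollary}
In the model of \cite{AG}, for each $\alpha\in(0,2)$ and $\beta\in(0,1/2)$ there is a smooth compactly supported $\tilde\varphi$, equal to $1$ on $[-1,1]$ and depending only on $(\alpha,\beta)$, for which \eqref{eq:Qn} satisfies
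$$Q_n-IV=\frac{Z_n}{\sqrt n}+O_\PP\big(n^{-\beta(2-\alpha/2)}\big).$$
This estimator is efficient as soon as $\beta>1/(4-\alpha)$.
\end{corollary}
\begin{proof}
Write $\sum_jw_jz^j=\prod_s(z-2^s)/(1-2^s)$, the product being over the finitely many exponents $s=2-2l-j\alpha$ which occur in \eqref{eq:exp}. They are nonzero by \eqref{eq:S}. Take $\tilde\varphi=\sum_jw_j\varphi(\cdot/2^j)$ and apply \eqref{eq:exp} at the thresholds $2^jn^{-\beta}$.
\end{proof}

\section{Preliminary results}\label{S:prel}
Let $h$ be smooth, and bounded together with each of its derivatives. We write
$$\delta_yh(x)=h(x+y)-h(x)-\chi(y)h'(x),\qquad L_\theta h=\int\delta_yh\;\nu_\theta(dy),\qquad \cB_t=\int L_\theta\,m_t(d\theta).$$
The generator of $X$ at time $t$, its main part and their difference are
$$\cA_th=b_th'+\frac{c_t}2h''+\int\delta_yh\,F_t(dy),\qquad \cG_th=\frac{c_t}2h''+\cB_th,\qquad \cD_t=\cA_t-\cG_t .$$
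All these operators commute with differentiation. For $u\in(0,1]$ put $|h|_k=\max_{i\le k}u^i\|h^{(i)}\|_\infty$. We say that such an operator $L$ has \emph{order} $s$ if $\|Lh\|_\infty\le Cu^{-s}|h|_2$ for all $h$ and $u$. In that case $|Lh|_k\le Cu^{-s}|h|_{k+2}$ for all $k$, with the same $C$.

\begin{lemma}\label{l:op}
Suppose that A1 and A2 hold.
\begin{enumerate}
\item For fixed $s\in(1,2)$, $L_\theta$ has order $s$, uniformly over $p\le s$.
\item $\cB_t$ has order $1+\frac\alpha2$, and $\|(\cB_t-\cB_{t'})h\|_\infty\le C\|m_t-m_{t'}\|_*\,u^{-1-\alpha/2}|h|_2$.
\item $\cD_t$ has order $r\vee1$. If $h$ vanishes outside $[-2u,2u]$ and $|x|\le u$, then
$$|\cD_th(x)-b'_th'(x)|\le Cu^{-r}|h|_2 .$$
\end{enumerate}
\end{lemma}

\begin{lemma}\label{l:R}
Suppose that A1--A3 hold. Then $\E|R([0,1],\Delta)-IV|\le C\sqrt\Delta$, the convergence \eqref{eq:Zn} holds, and $\frac{2n}3\sum_if_{t_i}^2(\Delta X'_i)^4\to V$ in probability for the mesh $1/n$.
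\end{lemma}

These two lemmas are proved in the Appendix. The next one is a deterministic version of the argument of \cite{JN}.

\begin{lemma}\label{l:filter}
For all $y\in\R^{2N+1}$, $x\in\R$ and $w\in\mathcal W$,
$$|(\hat w(y)*y)_0-x|\le3e^N\max_{0\le k\le N}|(w*y)_k-x| .$$
\end{lemma}
\begin{proof}
Subtracting a constant from $y$ does not change \eqref{eq:LP}, so we may take $x=0$. Let $\eta$ be the maximum on the right. By minimality, $|(\hat w*y)_k-(\hat w*y)_0|\le2\eta$ for all $k$. In the identity
$$\sum_kw_k(\hat w*y)_k=\sum_j\hat w_j(w*y)_j,$$
the left side is therefore within $2e^N\eta$ of $(\hat w*y)_0$. The right side has modulus at most $e^N\eta$.
\end{proof}

The lower bound rests on the following fact, proved in Section \ref{S:prop}: on a large range of frequencies, a bounded mixture of stable exponents imitates a Gaussian exponent.

\begin{proposition}\label{p:approx}
For each $\Lambda>1$ there is a finitely supported signed measure $\mu_0$ on $[r,\alpha]$, with $\|\mu_0\|\le1$, such that
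$$\Big|\int\lambda^p\mu_0(dp)-\Lambda^{-2\rho}\lambda^2\Big|\le2\lambda^r\qquad\text{for }0\le\lambda\le\Lambda .$$
\end{proposition}

\section{Proof of main results}\label{S:proofs}
\subsection{Proof of Theorem \ref{th:exp}}
We write $g=g_u$ and $\E_i=\E[\,\cdot\,|\mathcal F_{t_i}]$. The notation $x\lesssim y$ means $x\le\Gamma_Ky$, where the constant $C$ in $\Gamma_K$ may be enlarged a fixed number of times. Since $\Delta\le u^2\le1$ and $r\ge\alpha/2$,
\begin{equation}\label{eq:powers}
\Delta^Hu^{1-\alpha/2}\le u^{2-r},\qquad u^{2-(r\vee1)}u^{1-\alpha/2}\le u^{2-r},\qquad \Delta\le u^{2-\alpha/2}\le u^{2-r}.
\end{equation}
We have $Q(I,\Delta,u)-R(I,\Delta)=\sum_if_{t_i}\xi_i$, where $\xi_i=g(Y_\Delta)-(Y'_\Delta)^2$ in the notation of Lemma \ref{l:incr} with $t=t_i$.

\medskip\noindent\emph{Step 1: the fluctuations.} Inserting $g(Y'_\Delta)$ gives
$$|\xi_i|\le C(\|G\|_\infty+\|G'\|_\infty)\big(u(|J_\Delta|\wedge u)+(Y'_\Delta)^21_{\{|Y'_\Delta|>u\}}\big).$$
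By Lemma \ref{l:incr},
\begin{equation}\label{eq:xi}
\|\xi_i\|_{L^2}\le C(\|G\|_\infty+\|G'\|_\infty)\,\Delta^{1/2}u^{2-\alpha/2}.
\end{equation}
The variables $f_{t_i}(\xi_i-\E_i\xi_i)$ are orthogonal and there are at most $1/\Delta$ of them. Their sum therefore has $L^2$ norm $\lesssim u^{2-\alpha/2}$.

\medskip\noindent\emph{Step 2: the conditional means.} Define
$$S_t=\sum_{j\ge1,\ l\ge0,\ j+l\le K}\frac{\Delta^{j+l-1}}{j!\,l!}\Big(\frac{c_t}2\Big)^l\cB_t^jg^{(2l)}(0).$$
We claim that
\begin{equation}\label{eq:mean}
\sum_i\E\big|\E_i\xi_i-\Delta S_{t_i}\big|\lesssim u^{2-r}+(\Delta/u^2)^K .
\end{equation}
Fix $t=t_i$ and let $h_k=\cG_t^kg$, an $\mathcal F_t$-measurable function. By the binomial formula,
$$h_k=\Big(\frac{c_t}2\Big)^kg^{(2k)}+\tilde h_k,\qquad \tilde h_k=\sum_{j=1}^k\binom kj\Big(\frac{c_t}2\Big)^{k-j}\cB_t^jg^{(2k-2j)} .$$
Lemma \ref{l:op} gives, for $k\le K$,
\begin{equation}\label{eq:hk}
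|g^{(2k)}|_2\lesssim u^{2-2k},\qquad|\tilde h_k|_2\lesssim u^{2-2k}u^{1-\alpha/2},\qquad\|h_{K+1}\|_\infty\lesssim u^{-2K}.
\end{equation}
We apply It\^o's formula to $s\mapsto\sum_{k=0}^K\frac{(\Delta-s)^k}{k!}h_k(Y_s)$. Its local martingale part is bounded, and so
\begin{equation}\label{eq:dynkin}
\begin{split}
\E_ig(Y_\Delta)={}&\sum_{k=0}^K\frac{\Delta^k}{k!}h_k(0)+\E_i\int_0^\Delta\frac{(\Delta-s)^K}{K!}h_{K+1}(Y_s)\,ds\\
&+\sum_{k=0}^K\E_i\int_0^\Delta\frac{(\Delta-s)^k}{k!}(\cA_{t+s}-\cG_t)h_k(Y_s)\,ds .
\end{split}
\end{equation}
As $g(x)=x^2$ on $[-u,u]$, the first term equals $\Delta c_t+\Delta S_t$. The second has modulus $\lesssim\Delta(\Delta/u^2)^K$. For the third we write
$$\cA_{t+s}-\cG_t=\tfrac12(c_{t+s}-c_t)\partial^2+(\cB_{t+s}-\cB_t)+\cD_{t+s}$$
and put $\pi_s=1_{\{|Y_s|>u\}}+u^{1-\alpha/2}$. On $[-u,u]$ we have $g^{(2k+1)}(x)=2x1_{\{k=0\}}$ and $g^{(2k+2)}(x)=2\cdot1_{\{k=0\}}$. Hence \eqref{eq:hk} and Lemma \ref{l:op} yield
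\begin{align*}
\big|\tfrac12h_k''(Y_s)-1_{\{k=0\}}\big|&\lesssim u^{-2k}\pi_s,\\
\big|(\cB_{t+s}-\cB_t)h_k(Y_s)\big|&\lesssim u^{-2k}\|m_{t+s}-m_t\|_*\,\pi_s,\\
\big|\cD_{t+s}h_k(Y_s)-2b'_{t+s}Y_s1_{\{|Y_s|\le u\}}1_{\{k=0\}}\big|&\lesssim u^{-2k}\big(u^{2-r}+u^{2-(r\vee1)}\pi_s\big).
\end{align*}
In the last line we used the local estimate of Lemma \ref{l:op} for $g^{(2k)}$ when $|Y_s|\le u$. We used the order $r\vee1$ for $g^{(2k)}$ when $|Y_s|>u$, and for $\tilde h_k$.

The factors $u^{-2k}$ are absorbed by $(\Delta-s)^k$. Subtracting $\E_i(Y'_\Delta)^2=\E_i\int_0^\Delta(c_{t+s}+2b'_{t+s}Y'_s)ds$ from \eqref{eq:dynkin}, we get
\begin{align*}
|\E_i\xi_i-\Delta S_t|\lesssim{}&\Delta\big(u^{2-r}+(\Delta/u^2)^K\big)+\E_i\int_0^\Delta\big|Y_s1_{\{|Y_s|\le u\}}-Y'_s\big|\,ds\\
&+\E_i\int_0^\Delta\big(|c_{t+s}-c_t|+\|m_{t+s}-m_t\|_*+u^{2-(r\vee1)}\big)\pi_s\,ds .
\end{align*}
Distinguishing whether $|Y'_s|\le u/2$ or not, we see that
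$$\big|Y_s1_{\{|Y_s|\le u\}}-Y'_s\big|\le2(|J_s|\wedge u)+3|Y'_s|1_{\{|Y'_s|>u/2\}} .$$
By Lemma \ref{l:incr} this has expectation at most $Cu^{2-\alpha/2}$, and also $\|\pi_s\|_{L^2}\le Cu^{1-\alpha/2}$. We sum over $i$ and use the Cauchy--Schwarz inequality, A3 and \eqref{eq:powers}. This gives \eqref{eq:mean}.

\medskip\noindent\emph{Step 3: the Riemann sum.} Each term of $S_t$ contains at least one factor $\cB_t$. Replacing the factors one at a time, Lemma \ref{l:op} gives
$$|S_t|\lesssim u^{1-\alpha/2},\qquad|S_t-S_{t'}|\lesssim u^{1-\alpha/2}\big(|c_t-c_{t'}|+\|m_t-m_{t'}\|_*\big).$$
Since $\cA_tf$ and $\cA_t(f^2)$ are bounded, It\^o's formula gives
\begin{equation}\label{eq:f}
\big|\E[f_t-f_{t'}|\mathcal F_{t'}]\big|+\E[(f_t-f_{t'})^2|\mathcal F_{t'}]\le C(t-t'),\qquad t'\le t .
\end{equation}
The union of the sampling intervals in the sum differs from $I$ by a set of measure at most $3\Delta$. By A3, $H\le1/2$ and \eqref{eq:powers},
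$$\E\Big|\Delta\sum_if_{t_i}S_{t_i}-\int_If_tS_t\,dt\Big|\lesssim\Delta^Hu^{1-\alpha/2}+\Delta\lesssim u^{2-r}.$$

\medskip\noindent\emph{Step 4: scaling.} We have $\cB_t^jg^{(2l)}(0)=\int_{\Theta^j}L_{\theta_1}\cdots L_{\theta_j}g^{(2l)}(0)\,dm_t^{\otimes j}$. For $j=1$, $g^{(2l+1)}(0)=0$, and a change of variable gives $L_\theta g^{(2l)}(0)=u^{2-2l-p}d_l(\theta)$.

Let $j\ge2$ and $\alpha'=\alpha\vee(1+\frac\alpha4)\in(1,2)$, so that $q+\alpha'=2+\frac\alpha2$. Every $L_\theta$ has order $\alpha'$. If a product of $j$ operators has one factor of order $q$ and the others of order $\alpha'$, its contribution to $S_t$ is
$$\lesssim\Delta^{j+l-1}u^{2-2l-q-\alpha'-2(j-2)}\le u^{4-q-\alpha'}=u^{2-\alpha/2}.$$
As $L_\theta$ has order $q$ when $p\le q$, we may restrict the integral to $\Theta_j$. For $p>q$ we have $L_\theta-L^0_\theta=\sigma(p-1)^{-1}\partial$, which has order $1$, hence order $q$, uniformly. We may therefore replace the $L_{\theta_k}$ by $L^0_{\theta_k}$ one at a time. Finally $L^0_\theta[h(\cdot/u)]=u^{-p}(L^0_\theta h)(\cdot/u)$, which gives the terms of \eqref{eq:exp}. The bound on $d_l$ follows from the order estimates with $u=1$. \qed

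\subsection{Proof of Theorem \ref{th:eff}}
With the choices \eqref{eq:tuning}, the condition on $\varphi$ gives $\Gamma_K=\exp(O(K\log K))$. Thus $\Gamma_K$, $e^N$ and $B_n$ are all $n^{o(1)}$. For large $n$ the thresholds $u=2^ju_n$, $0\le j\le2N$, satisfy \eqref{eq:range} with $\Delta=1/n$. They are uniformly $n^{-1/2+o(1)}$, and $(\Delta/u^2)^K\le n^{-2}$. For each block $I$, Theorem \ref{th:exp} reads
\begin{equation}\label{eq:y}
y_j^I=R(I,1/n)+\int2^{js}\,\mathfrak m_I(ds)+\cE_{I,j},\qquad\max_{I,j}\E|\cE_{I,j}|\le n^{-1+r/2+o(1)} .
\end{equation}
Here $\mathfrak m_I$ is the random signed measure obtained by collecting the terms of \eqref{eq:exp} at $u=u_n$ according to the exponent $s$ of $u$. It is carried by the set $\mathbb S$ of \eqref{eq:S}. Since $\Delta\le u_n^2$ and all indices are below $2$, we have $\|\mathfrak m_I\|\le C\Gamma_K$.

Fix $\omega$, with $M$ and $\kappa$ as in A4. On $I$ the indices lie in $M$ intervals of length at most $Mn^{-\kappa/K}$. We classify the exponents $2-2l-\sum p_k$ by the value of $l$ and by the number of $p_k$ in each of these intervals. This shows that $\mathfrak m_I$ is carried by at most $(K+1)^{M+1}$ intervals of length at most $KMn^{-\kappa/K}$. In each of them which meets $\mathbb S$ choose a point $s_k\in\mathbb S$, and set
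$$P(z)=\sum_jw_jz^j:=\prod_k\Big(\frac{z-2^{s_k}}{1-2^{s_k}}\Big)^{D},\qquad D=\lceil2K/\kappa\rceil .$$
Then $P(1)=1$, and the degree of $P$ is at most $d_n=D(K+1)^{M+1}$. This is bounded by a power of $\log\log n$, so $d_n=o(N)$. By \eqref{eq:S} each linear factor has bounded coefficients, whence $\sum|w_j|\le C^{d_n}$. It follows that $w\in\mathcal W$ for large $n$.

For $s\le2$, the $k$-th linear factor at $z=2^s$ has modulus at most $C(1\wedge|s-s_k|)$. Hence, $|\mathfrak m_I|$-almost everywhere,
$$|P(2^s)|\le C^{d_n}(KM)^Dn^{-\kappa D/K}\le n^{-2+o(1)} .$$
For $n$ larger than some $n_0(M,\kappa)$ we thus have, for all $I$ and $0\le k\le N$,
$$\Big|\sum_jw_j\int2^{(j+k)s}\,\mathfrak m_I(ds)\Big|\le4^N\int|P(2^s)|\,|\mathfrak m_I|(ds)\le\frac1n .$$
Lemma \ref{l:filter} is deterministic, so it does not matter that $w$ depends on $\omega$. We apply it with $x=R(I,1/n)$ and sum over the blocks. For $n\ge n_0(M,\kappa)$,
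$$|\widehat{IV}_n-R_n|\le3e^N\sum_I\Big(\frac1n+e^N\sum_{j=0}^{2N}|\cE_{I,j}|\Big).$$
This inequality holds for all large $n$ almost surely, hence with probability tending to $1$. By \eqref{eq:y} its right side has expectation at most $n^{-1+r/2+o(1)}$. This proves the first part of \eqref{eq:eff}.

By \eqref{eq:xi} with $u=u_n$, we have $n\sum_i\E\xi_i^2=O(nu_n^{4-\alpha})=n^{-1+\alpha/2+o(1)}\to0$. As $g_{u_n}(\Delta X_i)=(\Delta X'_i)^2+\xi_i$, the triangle inequality in $\ell^2$ and Lemma \ref{l:R} give $\hat V_n\to V$. The limit theorems follow from \eqref{eq:Zn}. \qed

\subsection{Proof of Theorem \ref{th:up}}
We may assume $\epsilon<\rho$. Constants may now depend on $\epsilon$ and $\varphi$. For $h>0$ put
$$x_h=\frac{\cosh(h(2-r)/2)}{\cosh(h(\alpha-r)/2)} .$$
Since $(2-r)^2-(\alpha-r)^2=4\rho^2$, we have $x_h=1+\frac12\rho^2h^2+O(h^4)$, so $h^{-1}\arccosh x_h\to\rho$ as $h\to0$. Fix $h>0$ and $\beta<1/2$ with
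\begin{equation}\label{eq:h}
2\beta h^{-1}\arccosh x_h>\rho-\epsilon/2 ,
\end{equation}
and fix an integer $K\ge2/(1-2\beta)$.

\medskip\noindent\emph{Step 1: combining meshes.} Let $D=\lceil\log n\rceil$, $\Delta_0=1/n$ and $\Delta_k=kD/n$ for $1\le k<K$. The Lagrange weights $\lambda_k=\prod_{i\ne k}\Delta_i/(\Delta_i-\Delta_k)$ satisfy
$$\sum_k\lambda_k=1,\qquad\sum_k\lambda_k\Delta_k^i=0\quad(1\le i<K),\qquad|\lambda_k|\le C/D\quad(k\ge1).$$
Set $\bar Q(u)=\sum_k\lambda_kQ([0,1],\Delta_k,u)$, which is observed, and $\bar R=\sum_k\lambda_kR([0,1],\Delta_k)$. All terms of \eqref{eq:exp} with $j+l\ge2$ cancel. For large $n$ and all $u\in[n^{-\beta},1]$ we obtain
\begin{equation}\label{eq:Qbar}
\bar Q(u)=\bar R+\int_0^1f_t\int_\Theta d_0(\theta)\,u^{2-p}\,m_t(d\theta)\,dt+\bar\cE(u),\qquad\E|\bar\cE(u)|\le Cu^{2-r}.
\end{equation}
Moreover $\bar R-R_n=\sum_{k\ge1}\lambda_k(R([0,1],\Delta_k)-R_n)$. Lemma \ref{l:R} therefore gives
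\begin{equation}\label{eq:Rbar}
\E|\bar R-R_n|\le CD^{-1}\sqrt{D/n}\le C(n\log n)^{-1/2}.
\end{equation}

\medskip\noindent\emph{Step 2: combining thresholds.} In this proof let $N=\lfloor\beta h^{-1}\log n\rfloor$, and let $\mathcal T_{2N}$ be the Chebyshev polynomial of degree $2N$. It is even, so there are real numbers $\varpi_j$ with
$$\Pi(s):=\mathcal T_{2N}\Big(\frac{\cosh(hs/2)}{\cosh(h(\alpha-r)/2)}\Big)=\sum_{j=-N}^N\varpi_je^{jhs}.$$
We have $|\Pi|\le1$ on the imaginary axis, whence $|\varpi_j|\le1$. We also have $|\Pi|\le1$ on $[0,\alpha-r]$. Let $\Pi_+(s)=\sum_{j=0}^N\varpi_je^{jhs}$. Then $|\Pi_+|\le N+1$ on $(-\infty,0]$ and $|\Pi-\Pi_+|\le N$ on $[0,\infty)$. Hence, using \eqref{eq:h}, for large $n$
$$\sup_{s\le\alpha-r}|\Pi_+(s)|\le N+1,\qquad\Pi_+(2-r)\ge\tfrac12e^{2N\arccosh x_h}-N\ge n^{\rho-\epsilon/2}.$$
For $0\le j\le N$ put $v_j=e^{-jh}\in[n^{-\beta},1]$, and define
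$$w_j=\frac{\varpi_j\,e^{jh(2-r)}}{\Pi_+(2-r)},\qquad\widetilde{IV}_n=\sum_{j=0}^Nw_j\,\bar Q(v_j).$$
Then $\sum w_j=1$. For $p\le\alpha$, both
$$\Big|\sum_jw_jv_j^{2-p}\Big|=\frac{|\Pi_+(p-r)|}{\Pi_+(2-r)}\qquad\text{and}\qquad\sum_j|w_j|v_j^{2-r}=\frac{\sum_j|\varpi_j|}{\Pi_+(2-r)}$$
are at most $(N+1)n^{-\rho+\epsilon/2}$. By \eqref{eq:Qbar}, $\E|\widetilde{IV}_n-\bar R|\le Cn^{-\rho+\epsilon}$. The theorem follows from \eqref{eq:Rbar} and Lemma \ref{l:R}, all constants being uniform over $\mathcal S(\alpha,r)$. \qed

\subsection{Proof of Theorem \ref{th:low}}
Constants may depend on $\varphi$ and on the function $\vartheta$ below. Take $\Lambda=\sqrt n\log n$ and $\eta=(\log n)^{-2}$.

\medskip\noindent\emph{Step 1: the perturbation.} Let $\Phi_0(\lambda)=\int\lambda^p\mu_0(dp)-\Lambda^{-2\rho}\lambda^2$ be the function of Proposition \ref{p:approx}. Let $\vartheta$ be a fixed smooth probability density supported in $(1/2,1)$, and set
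$$\Phi(\lambda):=\int\Phi_0(s|\lambda|)\vartheta(s)\,ds=\int|\lambda|^p\mu(dp)-\delta\lambda^2 .$$
Here $\mu$ is finitely supported in $[r,\alpha]$, $\|\mu\|\le1$, and $\frac14\Lambda^{-2\rho}\le\delta\le1$. For $\lambda>0$ we have $\Phi(\lambda)=\int\Phi_0(x)\vartheta(x/\lambda)\lambda^{-1}dx$. Differentiating this expression gives
\begin{equation}\label{eq:symbol}
|\Phi^{(i)}(\lambda)|\le C|\lambda|^{r-i},\qquad0<|\lambda|\le\Lambda,\quad0\le i\le3 .
\end{equation}
Let $\Psi(\lambda)=\Phi(\lambda)\varphi(2\lambda/\Lambda)$, which equals $\Phi$ on $[-\Lambda/2,\Lambda/2]$, and let $k(x)=-\frac1{2\pi}\int\Psi(\lambda)e^{-i\lambda x}d\lambda$. This function is real and even.

The function $\Psi$ is the sum, over $\ell=\Lambda,\Lambda/2,\Lambda/4,\dots$, of the pieces $\Phi(\lambda)[\varphi(2\lambda/\ell)-\varphi(4\lambda/\ell)]$, supported in $\ell/4\le|\lambda|\le\ell$. By \eqref{eq:symbol} and three integrations by parts, the Fourier transform of such a piece is bounded by $C\ell^{1+r}(1\wedge|\ell x|^{-3})$. As $r<2$, summation over $\ell$ gives
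\begin{equation}\label{eq:k}
|k(x)|\le C\big(\Lambda\wedge|x|^{-1}\big)^{1+r}.
\end{equation}
In particular $k$ is integrable. Fourier inversion and $\Psi(0)=0$ give $\Psi(\lambda)=\int(1-\cos\lambda x)k(x)dx$.

\medskip\noindent\emph{Step 2: three L\'evy processes.} Define $X^0,X^1,X^2$ by $\E e^{i\lambda X^j_t}=e^{-t\psi_j(\lambda)}$, where
$$\psi_0(\lambda)=\frac{\lambda^2}2+\sqrt\eta\Big(|\lambda|^r+|\lambda|^\alpha+\int|\lambda|^p\,|\mu|(dp)\Big),\qquad\psi_1=\psi_0+\eta\Phi,\qquad\psi_2=\psi_0+\eta\Psi .$$
Recall that $|\lambda|^p=\int(1-\cos\lambda x)C_p|x|^{-1-p}dx$, with $C_p$ continuous and positive on $(0,2)$. For large $n$, $X^0$ and $X^1$ are therefore symmetric L\'evy processes in $\mathcal S(\alpha,r)$, with $T=0$ and a nonnegative finitely supported $m$ of mass $O(\sqrt\eta)$. Their integrated volatilities are $1$ and $1-2\eta\delta$.

The L\'evy density $F^0$ of $X^0$ satisfies
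\begin{equation}\label{eq:F0}
F^0(x)\ge C^{-1}\sqrt\eta\,\big(|x|^{-1-r}+|x|^{-1-\alpha}\big).
\end{equation}
By \eqref{eq:k}, $F^2=F^0+\eta k$ is nonnegative for large $n$. So $X^2$ is a symmetric L\'evy process with L\'evy density $F^2$ and integrated volatility $1$. With the same $m$ as for $X^0$, its remainder satisfies $|T(y)|\le C\eta(\Lambda\wedge|y|^{-1})^r$. The integral in A2 is thus $O(\eta\log\Lambda)=o(1)$, and $X^2\in\mathcal S(\alpha,r)$ for large $n$.

\medskip\noindent\emph{Step 3: the processes cannot be distinguished.} Let $\PP_j^n$ be the law of the observations of $X^j$. The characteristic functions of $X^1_{1/n}$ and $X^2_{1/n}$ agree on $[-\Lambda/2,\Lambda/2]$ and are bounded by $e^{-\lambda^2/(4n)}$. Their densities therefore differ by at most $C\sqrt n\,e^{-(\log n)^2/16}$, uniformly. Since $0\le\psi_j(\lambda)\le C|\lambda|^r$ for $|\lambda|\le1$,
$$\PP(|X^j_{1/n}|>n)\le\frac n2\int_{-2/n}^{2/n}\big(1-e^{-\psi_j(\lambda)/n}\big)d\lambda\le Cn^{-1-r}.$$
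The two densities are thus at $L^1$ distance $o(1/n)$. The increments are independent, so $\|\PP_1^n-\PP_2^n\|\to0$.

Suppose now that $r=\alpha/2$. By symmetry of $F^0$ and $F^2$, the processes $X^0$ and $X^2$ are the same measurable function of a standard Brownian motion and an independent Poisson measure, with intensity $dt\,F^0(x)dx$ or $dt\,F^2(x)dx$ on $[0,1]\times\R$. The Hellinger affinity of the laws of these Poisson measures is $\exp(-\frac12\int(\sqrt{F^0}-\sqrt{F^2})^2dx)$. By \eqref{eq:k} and \eqref{eq:F0},
$$\int\big(\sqrt{F^0}-\sqrt{F^2}\big)^2dx\le\eta^2\int\frac{k^2}{F^0}\,dx\le C\eta^{3/2}\Big(\int_0^1\big(\Lambda\wedge x^{-1}\big)^{2+\alpha}x^{1+\alpha}dx+\int_1^\infty x^{-1-r}dx\Big).$$
This is $O(\eta^{3/2}\log n)=o(1)$. Hence $\|\PP^n_0-\PP^n_2\|\to0$, and so $\|\PP_0^n-\PP_1^n\|\to0$.

\medskip\noindent\emph{Step 4: conclusion.} We compare $X^1$ with $X^2$, or with $X^0$ if $r=\alpha/2$. The two integrated volatilities differ by
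$$2\eta\delta\ge\tfrac12n^{-\rho}(\log n)^{-2-2\rho}.$$
As $\rho<1$, this exceeds $2n^{-\rho}(\log n)^{-4}$ for large $n$. No value of $U_n$ is then within $n^{-\rho}(\log n)^{-4}$ of both, and the two error probabilities add up to at least $1-o(1)$. \qed

\section{Proof of Proposition \ref{p:approx}}\label{S:prop}
Put $L=\log\Lambda$ and $\tau=\alpha-r$. Let $w$ be a finite signed measure on $[0,L]$, and let $\mathcal L(s)=\int e^{st}w(dt)$. We first show that
\begin{equation}\label{eq:PL}
\Lambda^{-2\rho}\,|\mathcal L(2-r)|\le\max\Big(\|w\|,\ \sup_{[0,\tau]}|\mathcal L|\Big).
\end{equation}
On the domain $\mathcal O=\{\operatorname{Re}s>0\}\setminus(0,\tau]$, the principal square root $\zeta(s)=\sqrt{s^2-\tau^2}$ is holomorphic. Its real part tends to $0$ at each finite boundary point. The numbers $s$ and $\zeta(s)$ lie in the same closed quadrant, so $|s-\zeta|^2\le|s-\zeta||s+\zeta|=\tau^2$.

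The function $\mathcal L$ is entire and $|\mathcal L(s)|\le\|w\|e^{L\operatorname{Re}s}$ for $\operatorname{Re}s\ge0$. Hence $\mathcal Le^{-L\zeta}$ is bounded on $\mathcal O$. The boundary of $\mathcal O$ consists of the imaginary axis and $[0,\tau]$, and there the upper limit of $|\mathcal Le^{-L\zeta}|$ is at most the right side of \eqref{eq:PL}. By the Phragm\'en--Lindel\"of principle the same bound holds on $\mathcal O$. Since $\zeta(2-r)=2\rho$, this proves \eqref{eq:PL}.

Let $\mathcal C\subset C([0,L])$ be the set of functions at uniform distance less than $2$ from some $t\mapsto\int e^{st}\mu(ds)$, with $\mu$ finitely supported in $[0,\tau]$ and $\|\mu\|\le1$. This set is open and convex. Suppose it does not contain $t\mapsto\Lambda^{-2\rho}e^{(2-r)t}$. The Hahn--Banach theorem then gives $w\ne0$ with
$$\Lambda^{-2\rho}\mathcal L(2-r)\ge\sup_{\psi\in\mathcal C}\int\psi\,dw=\sup_{[0,\tau]}|\mathcal L|+2\|w\|,$$
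which contradicts \eqref{eq:PL}. So this function belongs to $\mathcal C$. Setting $\lambda=e^t$ and $p=r+s$, and multiplying by $\lambda^r$, we obtain the required inequality for $1\le\lambda\le\Lambda$. For $\lambda\le1$ each of its two terms has modulus at most $\lambda^r$. \qed

\appendix
\section{Appendix}
\subsection{Proof of Lemma \ref{l:incr}}
For $0<y\le1$, monotonicity and A2 give
$$\bar F_t(y)\le\frac2y\int_{y/2}^y\big(Az^{-\alpha}+|T_t(z)|\big)dz\le C(y^{-\alpha}+y^{-r})\le Cy^{-\alpha}.$$
Negative $y$ are treated in the same way. It follows that
$$F_t(|y|>u)\le Cu^{-\alpha},\qquad\int_{|y|\le u}y^2F_t(dy)\le Cu^{2-\alpha},\qquad\int_{|y|>u}|\chi(y)|F_t(dy)\le Cu^{-\alpha/2},$$
where the last bound uses $|y|^{-\alpha}\le|y|^{-1-\alpha/2}$ for $|y|\le1$.

The variable $J_s$ is the sum of three terms. The first is a drift, whose square is at most $C\Delta^2u^{-\alpha}\le C\Delta u^{2-\alpha}$. The second is the compensated sum of the jumps of size at most $u$, whose variance is at most $C\Delta u^{2-\alpha}$. The third is the sum of the larger jumps, which vanishes outside an event of probability at most $C\Delta u^{-\alpha}$. This proves the bound on $\E(|J_s|\wedge u)^2$.

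For small $\Delta$ the drift of $Y'_s$ is at most $u/4$. The exponential inequality for continuous martingales and \eqref{eq:range} then give $\PP(|Y'_s|>u/2)\le2e^{-u^2/(32A\Delta)}\le C\Delta^4$. If $|Y_s|>u$, then $|Y'_s|>u/2$ or $|J_s|\wedge u>u/2$, and Markov's inequality gives the third bound. The moment bounds follow from the Burkholder--Davis--Gundy inequality. \qed

\subsection{Proof of Lemma \ref{l:op}}
We have $|\delta_yh|\le2|h|_2\min(y^2/u^2,|y|/u)$ for $|y|\le1$, and $|\delta_yh|\le3|h|_2/u$ for $|y|>1$. For $s\in(1,2)$ this gives
$$\int_{|y|\le1}|\delta_yh|\,|y|^{-1-s}dy+\int_{|y|>1}|\delta_yh|\,|y|^{-1-\alpha_0/2}dy\le C_s\,u^{-s}|h|_2,$$
and point 1 follows.

For $p\in[\alpha_0,\alpha]$, both $p|y|^{-1-p}$ and its derivative in $p$ are bounded by $C|y|^{-2-\alpha/2}$ when $|y|\le1$, because $\alpha<1+\frac\alpha2$. They are bounded by $C|y|^{-1-\alpha_0/2}$ when $|y|>1$. Thus $L_\theta h(x)$ and its derivative in $p$ are at most $Cu^{-1-\alpha/2}|h|_2$ in modulus. This is point 2.

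For $y>0$,
$$\delta_yh(x)=\int_0^11_{\{z<y\}}[h'(x+z)-h'(x)]\,dz+h(x+y)-h(x+\chi(y)),$$
and there is a similar formula for $y<0$. The measures $F_t$ and $\nu_\theta$ give bounded mass to $\{|y|>1\}$. By Fubini's theorem,
$$\cD_th(x)=b_th'(x)+\int_{-1}^1\sgn(z)[h'(x+z)-h'(x)]\,T_t(z)\,dz+O(\|h\|_\infty).$$
For $|z|\le1$ we have
$$|h'(x+z)-h'(x)|\le2u^{-2}(|z|\wedge u)|h|_2\le2u^{-(r\vee1)}|z|^{r-1}|h|_2 .$$
So $\cD_t$ has order $r\vee1$ by A2. If $r\ge1$, then $b'=0$ and this is also the local estimate. If $r<1$, then
$$\cD_th(x)-b'_th'(x)=\int_{-1}^1\sgn(z)h'(x+z)T_t(z)\,dz+O(\|h\|_\infty).$$
Under the conditions of point 3 the integrand vanishes for $|z|>3u$. For $|z|\le3u$ we have $1\le(3u)^{1-r}|z|^{r-1}$, and A2 gives the bound $Cu^{-r}|h|_2$. \qed

\subsection{Proof of Lemma \ref{l:R}}
Let $\zeta_i=(X'_{t_{i+1}}-X'_{t_i})^2-\int_{t_i}^{t_{i+1}}c_sds=2\int_0^\Delta Y'_s\,dY'_s$. Then $|\E_i\zeta_i|\le C\Delta^{3/2}$ and $\E_i\zeta_i^2\le C\Delta^2$. For any $\mathcal F_{t_i}$-measurable variables $\eta_i$ it follows that
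\begin{equation}\label{eq:UT}
\E\Big|\sum_i\eta_i\zeta_i\Big|\le C\sqrt\Delta\,\Big(\Delta\sum_i\E\eta_i^2\Big)^{1/2}.
\end{equation}
Up to a boundary term $O(\Delta)$, the difference $R([0,1],\Delta)-IV$ equals
$$\sum_if_{t_i}\zeta_i-\sum_ic_{t_i}\int_{t_i}^{t_{i+1}}(f_t-f_{t_i})dt-\sum_i\int_{t_i}^{t_{i+1}}(f_t-f_{t_i})(c_t-c_{t_i})dt .$$
By \eqref{eq:f}, the terms of the second sum have conditional means $O(\Delta^2)$ and second moments $O(\Delta^3)$, so this sum is $O(\Delta)$ in $L^2$. By \eqref{eq:f} and A3, the third sum is $O(\Delta^{1/2+H})$ in $L^1$. With \eqref{eq:UT} this gives the first claim.

Now let $\Delta=1/n$. We use \cite[Theorem 5.4.2]{JP}, which applies to a continuous It\^o semimartingale with bounded drift and volatility. It states that $\sqrt n\sum_{t_{i+1}\le t}\zeta_i$ converges stably in law, as a process, to $\sqrt2\int_0^tc_s\,dW'_s$, where $W'$ is a Brownian motion independent of $\mathcal F$. For the step process $f^{(k)}_t=f_{\lfloor kt\rfloor/k}$ we deduce that $\sqrt n\sum_if^{(k)}_{t_i}\zeta_i\to\sqrt2\int_0^1f_s^{(k)}c_s\,dW'_s$ stably. By \eqref{eq:UT} and \eqref{eq:f}, replacing $f^{(k)}_t$ by $f_t$ changes each side by $O(k^{-1/2})$ in $L^1$, uniformly in $n$. Letting $k\to\infty$ gives \eqref{eq:Zn}.

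Finally, It\^o's formula for $(Y')^4$ and $(Y')^2$ gives
$$\E\big|\E_i(\Delta X'_i)^4-3c_{t_i}^2\Delta^2\big|\le C\Delta\int_{t_i}^{t_{i+1}}\|c_t-c_{t_i}\|_{L^2}\,dt+C\Delta^{5/2}.$$
By A3 and \eqref{eq:f}, $\frac{2n}3\sum_if_{t_i}^2\E_i(\Delta X'_i)^4\to V$ in $L^1$. The corresponding sum of martingale differences has variance $O(n^3\Delta^4)=O(1/n)$, which proves the last claim. \qed

\end{document}
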